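\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{it}{12pt}{12pt}{\itshape}{}{\bfseries}{.}{ }{\thmnumber{(#2) }\thmname{#1}\thmnote{ (#3)}}
\newtheoremstyle{rm}{12pt}{12pt}{}{}{\bfseries}{.}{ }{\thmnumber{(#2) }\thmname{#1}\thmnote{ #3}}
\theoremstyle{it}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{rm}
\newtheorem{ex}[thm]{Example}
\newtheorem{cex}[thm]{Counterexample}

\newcommand{\movement}[1]{\stepcounter{section}\section*{\large #1}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1}: {\it #2.}}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\m}{\mathfrak m}
\newcommand{\q}{\mathfrak q}
\newcommand{\ep}{\varepsilon}
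\newcommand{\bX}{\mathbf X}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\setcounter{section}{-1}

\noindent
{\LARGE\bf Variations on a theme of\\[4pt] Grothendieck and Serre}\medskip\\
{\large Or, principal bundles where the special fiber has a node}

\bigskip\bigskip

\noindent
In 1958 Serre \cite{serre} and Grothendieck \cite{torsion} conjectured that a principal bundle with reductive structure group over a regular local ring is trivial if it is trivial over the fraction field. That conjecture is our theme. Fedorov and Panin \cite{fp,panin} proved it for rings containing a field. After work of several authors, among them \v Cesnavi\v cius and Fedorov \cite{ces,cf}, Liu \cite{liu} has recently proved it for all rings geometrically regular over a Dedekind ring, and so for all unramified rings. These proofs move the bundle to the projective line, where they rest on descendants of Grothendieck's splitting theorem \cite{kansas,harder}.

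Much less is known for the remaining rings, in which the residue characteristic $p$ lies in the square of the maximal ideal. The conjecture holds for tori \cite{cts} and a few other special groups. It holds in dimension one \cite{nis84,guo22}, and hence for henselian rings. In dimension two it holds for quasi-split groups \cite{nis89,guo26}. The parallel conjecture of Gersten in $K$-theory is false for ramified rings \cite{feld,openai}.

Martens and Thaddeus \cite{mt} extended Grothendieck's theorem by letting the line degenerate to a chain of lines. Here such a degeneration is put to arithmetic use. We regard a node of the special fiber as the node of a chain of two lines, and we smooth the chain together with the bundle. The chief outcome is the following.

\begin{main}
Let $R$ be a regular local ring, of any dimension, whose residue characteristic is a product $p=xy$ of two members of a regular system of parameters. Let $G$ be any reductive group scheme over $R$. Then every principal $G$-bundle over $R$ which is trivial over the fraction field is trivial.
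\end{main}

Such a ring is not geometrically regular over any discrete valuation ring. There are four variations, on bundles over:

\begin{enumerate}
\item a {\it conic bundle} $uv=\delta$ over an unramified ring, where we prove the conjecture for groups defined over the base; this covers the ramified rings $p=uv+f(t_1,\dots,t_n)$ with $f$ arbitrary;
\item an {\it arithmetic surface}, where we prove it for all groups;
\item a {\it semistable scheme}, where we reduce it to the generic points of the strata; and
\item a {\it double crossing}, that is, a semistable scheme without triple points, where we prove it for all groups.
\end{enumerate}

This falls short of the full conjecture. In particular, semistable schemes with triple points are not settled here for arbitrary groups.

Several ideas are borrowed. Variation 3 adapts the presentation lemmas of Lindel \cite{lindel} and of Colliot-Th\'el\`ene and Ojanguren \cite{cto}, and the device of making a group constant by enlarging the base goes back to Ojanguren and Panin \cite{op}. Bruneaux and Scavia \cite{bs} deform rational sections of bundles on smooth relative curves by smoothing combs. Variation 2 has a similar aim, but uses the homogeneity that underlies the wonderful compactification \cite{dcp}. Liu's theorem is used throughout.

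\movement{Theme: an unramified ring}

Reductive group schemes have connected fibers, and a {\it $G$-bundle} is a $G$-torsor. A bundle over an integral scheme is {\it rationally trivial} if it is trivial at the generic point. We say that {\it the conjecture holds for $R$} if, for every reductive $R$-group $G$, every rationally trivial $G$-bundle over $R$ is trivial.

\begin{thm}[Triviality for unramified rings]\label{liu}
The conjecture holds for every Noetherian local ring which is flat and geometrically regular over a Dedekind ring. In particular, it holds for every unramified regular local ring, that is, one which contains a field or satisfies $p\notin\m^2$.
\end{thm}

This is Liu's theorem \cite[1.3]{liu}.

\begin{thm}[Constancy for lines]\label{const}
Let $G$ be reductive over a field $L$. A $G$-bundle over $\PP^1_L$ which is trivial at one $L$-point is rationally trivial.
\end{thm}

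\begin{proof}
Over any field, and indeed over any semilocal ring, a $G$-bundle on $\PP^1$ has isomorphic restrictions to any two sections \cite{gille}, \cite[3.5]{cf}. Apply this over $L(t)$ to the given point and the generic point.
\end{proof}

We also need parameter spaces for bundles and for groups.

\begin{lem}\label{param}
Let $G$ be reductive over a regular local ring $R$.

{\rm (a)} There is a closed embedding $G\subset GL_n$. The quotient $Q=GL_n/G$ is smooth and affine over $R$, and every $G$-bundle over a local $R$-algebra is pulled back from $GL_n\to Q$.

{\rm (b)} There are a pinned split reductive group $G_0$ over $\Z$ and a finite group $\Gamma$ of pinned automorphisms such that $G$ is the twist of $G_0$ by a bundle with structure group $H=G_0^{\ad}\rtimes\Gamma$. For a closed embedding $H\subset GL_n$ over $\Z$, the scheme $B=GL_n/H$ is smooth and affine. It carries the $GL_n$-equivariant reductive group $G_B=GL_n\times^HG_0$, and $G$ is the pullback of $G_B$ by a point of $B(R)$.
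\end{lem}

\begin{proof}
The embeddings exist by Thomason \cite[\S3]{thomason}, the quotients are affine by Alper \cite[\S9]{alper}, and $GL_n$-bundles over local rings are trivial. For (b), let $G_0$ be split of the same type as $G$. Then $\Aut G_0$ is the semidirect product of $G_0^{\ad}$ with the constant group of pinned automorphisms \cite[XXIV 1.3]{sga3}. Since $R$ is normal, the connected components of $\Isom(G_0,G)/G_0^{\ad}$ are finite \'etale over $R$ \cite[X 5.16]{sga3}. Let $\Gamma$ be the stabilizer of one of them.
\end{proof}

\movement{Variation 1: a conic bundle}

Let $(A,\m)$ be a regular local ring and $\delta\in\m$ a nonzero element. Write
$$C(A,\delta)=\bigl(A[u,v]/(uv-\delta)\bigr)_{(\m,u,v)}.$$
This is the local ring at the node of a family of conics whose closed fiber is a chain of two lines. To smooth the node is to pass to
$$\tilde C(A,\delta)=C\bigl(A[[\ep]],\,\delta+\ep\bigr).$$
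Setting $\ep=0$ recovers $C(A,\delta)$. On the other hand, $\ep=uv-\delta$ can be eliminated, so the completion of $\tilde C(A,\delta)$ is $\hat A[[u,v]]$. Hence $\tilde C(A,\delta)$ is regular, and no more ramified than $A$.

\begin{prop}[Smoothing]\label{smoothing}
Let $G$ be reductive over $A$. Every rationally trivial $G$-bundle $E$ over $C(A,\delta)$ is the restriction of a rationally trivial $G$-bundle over $\tilde C(A,\delta)$.
\end{prop}

The bundle need not extend to the whole projective conic, and we do not try to extend it. We deform it freely near the node, and hold it constant near the locus where it is undefined.

\begin{proof}
Put $\tilde A=A[[\ep]]$. Let $\tilde X\subset\PP^2_{\tilde A}$ be the conic $uv=(\delta+\ep)w^2$, and let $X\subset\PP^2_A$ be its restriction to $\ep=0$. Both are integral and flat over their bases. The rings $C(A,\delta)$ and $\tilde C(A,\delta)$ are their local rings at the closed point $o=[0,0,1]$.

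\step{A}{Two charts}
By Lemma \ref{param}(a), $E$ is pulled back by a map $f$ from a neighborhood of $o$ in $X$ to $Q=GL_n/G$. We may take this neighborhood to be $U=\{b\ne0\}$, where $b$ is a form divisible by $w$ and nonzero at $o$. Both lines of the closed fiber pass through $o$, so $Y=\{b=0\}$ is finite over $A$. It contains the section $[1,0,0]$.

Choose a form $h$ in the ideal $(u,v)$ which vanishes at no closed point of $Y$. Then $V=\{h\ne0\}=\Spec\Lambda$ contains $Y$ and is smooth over $A$. Let $\beta=b^{\deg h}/h^{\deg b}\in\Lambda$. Thus $X=U\cup V$ and $U\cap V=\Spec\Lambda[1/\beta]$.

\step{B}{A formal lift}
Let $\mathfrak X$ be the $\ep$-adic completion of $\tilde X$, with affine open subsets $\mathfrak U$ and $\mathfrak V$ corresponding to $U$ and $V$. A smooth affine scheme has only trivial formal deformations, so we may fix an isomorphism
$$\mathfrak V\cong\Spf\Lambda[[\ep]]$$
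over $\tilde A$ which is the identity modulo $\ep$. Then $\mathfrak U\cap\mathfrak V=\Spf\Lambda[1/\beta][[\ep]]$.

Since $Q$ is smooth, $f$ lifts to $f_1\in Q(\cO(\mathfrak U))$. Let $f_2\in Q(\Lambda[[\ep]][1/\beta])$ be the image of $f\in Q(\Lambda[1/\beta])$. On $\mathfrak U\cap\mathfrak V$, both $f_1$ and $f_2$ lift $f$. The orbit maps $GL_n\to Q$ are smooth, so $f_2=\gamma f_1$ there, for some invertible matrix $\gamma\equiv1$ modulo $\ep$.

As $H^1(X,\cO)=0$, we can factor $\gamma$, one power of $\ep$ at a time, as
$$\gamma=\gamma_2^{-1}\gamma_1,\qquad \gamma_1\in GL_n(\cO(\mathfrak U)),\quad\gamma_2\in GL_n(\Lambda[[\ep]]),$$
with both factors congruent to $1$. Then $\gamma_1f_1$ and $\gamma_2f_2$ agree on the overlap. Moreover, $\gamma_2f_2$ is still a point of $Q$ over $\Lambda[[\ep]][1/\beta]$. That is, its poles along $\beta=0$ have order bounded independently of the power of $\ep$.

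\step{C}{Algebraization}
The equation $\beta=0$ in $\mathfrak V$ defines a closed formal subscheme of $\mathfrak X$. By Grothendieck's existence theorem \cite[\S5.1]{ega}, it is the completion of a Cartier divisor $\tilde Y\subset\tilde X$, finite over $\tilde A$. The section $[1,0,0]$ is a map $\Lambda\to A$ killing $\beta$. It induces $\Lambda[[\ep]]\to\tilde A$, so $\tilde Y$ contains a section of $\tilde X$.

Embed $Q$ in an affine space over $A$. For large $N$, the coordinates of $\gamma_1f_1$ and $\gamma_2f_2$ glue to sections of $\cO(N\tilde Y)$ over $\mathfrak X$. These are completions of unique sections over $\tilde X$. They satisfy the equations of $Q$ because their completions do. We obtain a morphism $\tilde X\setminus\tilde Y\to Q$ lifting $f$, and hence a $G$-bundle $\tilde E$ over $\tilde X\setminus\tilde Y$ whose restriction to $C(A,\delta)$ is $E$.

\step{D}{Rational triviality}
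Let $L$ be the fraction field of $\tilde A$. Then $\tilde X_L$ is a smooth conic with a rational point, so it is $\PP^1_L$. Let $y$ be one of the finitely many points of $\tilde Y_L$, and let $\hat\cO_y$ be the complete local ring of $\tilde X_L$ at $y$.

The $m$th infinitesimal neighborhood of $\tilde Y$ is finite over $\tilde A$, hence $\ep$-adically complete, hence equal to $\Spec\Lambda[[\ep]]/(\beta^{m+1})$. Therefore $\hat\cO_y$ is the completion of a local ring of $\Lambda[[\ep]]$. It is thus flat over $\Lambda$, and its fraction field contains that of $\Lambda$. Over the fraction field of $\hat\cO_y$, the bundle $\tilde E$ is given by $\gamma_2f_2$. So it is isomorphic to the bundle given by $f_2$, which is the pullback of the generic fiber of $E$ and hence trivial.

Gluing in the trivial bundle over each $\hat\cO_y$ now extends $\tilde E_L$ to all of $\tilde X_L$. The extension is trivial at each $y$, and one of these points is $L$-rational. By Theorem \ref{const}, $\tilde E$ is rationally trivial.
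\end{proof}

\begin{thm}[Triviality for conic bundles]\label{conic}
Let $G$ be reductive over an unramified regular local ring $A$. Then every rationally trivial $G$-bundle over $C(A,\delta)$ is trivial.
\end{thm}

\begin{proof}
The ring $\tilde C(A,\delta)$ is unramified. Apply Proposition \ref{smoothing} and Theorem \ref{liu}.
\end{proof}

\begin{ex}
Let $A=\Z[t_1,\dots,t_n]_{(p,t)}$ and $\delta=p-f$, where $f$ is any polynomial in $(t)^2$. Then $C(A,\delta)$ is the ramified regular local ring defined by $p=uv+f(t)$. Nothing is assumed about the singularities of $f$. If instead $\delta\in\m^2$, then $C(A,\delta)$ is singular, and the theorem applies all the same.
\end{ex}

\begin{cex}[where the conic is not split]
Consider the local ring at the origin of $\mathbb R[u,v,z]/(u^2+v^2+z^2)$. Hamilton's quaternions define a $PGL_2$-bundle over it which is nontrivial at the closed point. But $-1$ is a sum of two squares in the fraction field, so the bundle is rationally trivial. What fails above is the rational point in Step D.
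\end{cex}

\movement{Variation 2: an arithmetic surface}

From now on, $O$ is a discrete valuation ring of mixed characteristic, with uniformizer $\pi$ and residue field $\kappa$. Such a ring is excellent. The next theorem will start the induction of Variation 3. Its proof uses two lemmas on split groups, which are deferred to the Appendix.

\begin{thm}[Triviality for surfaces]\label{surface}
The conjecture holds for every two-dimensional regular local ring $R$ essentially of finite type over $O$.
\end{thm}

\begin{proof}
Let $E$ be a $G$-bundle over $X=\Spec R$ with a rational section $\sigma$. We will deform $\sigma$ into an unramified thickening of $X$.

\step{A}{The thickening}
Write $R$ as a quotient of a local ring of an affine space over $O$, and let $S$ be the completion of that local ring along the kernel. Then $S$ is geometrically regular over $O$. We have $R=S/I$, where $I$ is generated by part of a regular system of parameters.

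The schemes $B$ and $Q$ of Lemma \ref{param} are smooth, and $S$ is $I$-adically complete. So the $H$-bundle defining $G$ lifts to $S$, and then $E$ lifts to a $G$-bundle $\tilde E$ over $\bX=\Spec S$. By Theorem \ref{liu}, it suffices to show that $\tilde E$ is rationally trivial.

Below, to {\it split} $G$ means to trivialize the $H$-bundle. We write $T\subset G_0$ for the maximal torus.

\step{B}{A normal form for $\sigma$}
Let $\Delta\in\Z[G_0]$ be the equation of the complement of the big cell, as in the Appendix. \'Etale locally on $X$, split $G$ and trivialize $E$, so that $\sigma$ becomes a rational map to $G_0$. Expand the function $(g,h)\mapsto\Delta(g\sigma h)$ in a basis of the free abelian group $\Z[G_0\times G_0]$. Its coefficients generate a nonzero fractional ideal. After a faithfully flat extension, any other choices alter $\sigma$ by translations and by pinned automorphisms, and the latter preserve $\Delta$. Hence the fractional ideal is independent of the choices, and descends to a fractional ideal $\mathfrak a$ of $R$.

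Choose a curve in $X$ outside which $\sigma$ is regular. There is a sequence of blow-ups at closed points
$$X_n\to\cdots\to X_0=X$$
such that $\mathfrak a\cO_{X_n}$ is invertible and the components of the strict transform of the curve are regular \cite[Resolution of Surfaces, \S\S4, 15]{stacks}. Let $D$ run over these components and the exceptional curves. Each $D$ is regular, and $\sigma$ is regular outside their union.

Let $\cO$ be a strict henselization of $X_n$, and let $a$ generate $\mathfrak a\cO$. The function $\Delta(g\sigma h)/a$ has coefficients in $\cO$, not all in the maximal ideal. The residue field is separably closed, so this function takes a unit value at some $g,h\in G_0(\cO)$. By Lemma \ref{normal},
$$\sigma\in G_0(\cO)\,t\,G_0(\cO),$$
where $t$ is a point of $T$ over the fraction field on which all positive roots take values in $\cO$.

Since $\cO$ is factorial, $t$ is, up to $T(\cO)$, a product of dominant cocharacters evaluated at prime elements. The Cartan decomposition over a discrete valuation ring shows that the cocharacter attached to a prime element is determined by $\sigma$, and that it vanishes where $\sigma$ is regular. So we may take
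$$t=\prod_D\lambda_D(f_D),\eqno(*)$$
where $f_D$ is a local equation of $D$. Here $\lambda_D$ is a dominant section of the cocharacter lattice of $T$, twisted by the $H$-bundle through $H\to\Gamma$. It is defined at first over the generic point of $D$, and extends over $D$ because $D$ is normal.

\step{C}{Lifting the surface and its curves}
We construct regular schemes $\bX_i$, projective and birational over $\bX$, with the following properties. The generators of $I$ cut out $X_i$ transversally in $\bX_i$, and each exceptional curve of $X_i$ is the restriction of a chosen effective Cartier divisor on $\bX_i$.

Start with $\bX_0=\bX$, and let $z\in X_i$ be the next center. The exceptional curves have normal crossings, so there are two regular parameters at $z$ which include equations for the exceptional curves through $z$. Lift the two parameters to $\bX_i$, taking an equation of the chosen divisor whenever the parameter defines an exceptional curve. The lifts define a closed subscheme, supported at $z$, of the $I$-adic completion of $\bX_i$. By the existence theorem, this is the completion of a closed subscheme $\mathbf Z\subset\bX_i$.

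The only closed point of $\mathbf Z$ is $z$, so $\mathbf Z$ is regular of codimension two and transverse to $X_i$. Each chosen divisor either contains $\mathbf Z$ or misses it. Let $\bX_{i+1}$ be the blow-up along $\mathbf Z$. Its exceptional divisor, together with the strict transforms of the chosen divisors, lifts the exceptional curves of $X_{i+1}$.

Each remaining curve $D\subset X_n$ is finite over $X$. So it lies in an affine open subset where it has a single equation. Lifting this equation, and using the existence theorem again, we lift $D$ as well.

Let $\mathbf D$ be the sum of all the lifted divisors, and let $f_D$ now denote local equations for them. Let $X^{(m)}\subset\bX_n$ be defined by $I^{m+1}$. The ideal $J$ of $X^{(m)}$ in $X^{(m+1)}$ is a free $\cO_{X_n}$-module of finite rank. In particular, the $f_D$ are not zero divisors on any $X^{(m)}$.

\step{D}{Lifting the section}
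Call a section of $\tilde E$ over $X^{(m)}\setminus\mathbf D$ {\it admissible} if it has the following form over each strict henselization $\cO$ of $X^{(m)}$. Once $G$ is split and $\tilde E$ is trivialized, it equals $g\,t\,h$, with $g,h\in G_0(\cO)$ and $t$ given by $(*)$. This does not depend on the choices, since $H(\cO)$ is generated by $\Gamma$, by $T^{\ad}(\cO)$, and by the image of $G_0(\cO)$. Step B says that $\sigma$ is admissible on $X^{(0)}=X_n$.

We claim that every admissible section over $X^{(m)}$ has an admissible lift to $X^{(m+1)}$. \'Etale locally this is clear: lift $g$ and $h$. Any two lifts differ by a section of $\Lie G\otimes J$ with poles along the curves $D$. Let $\cN$ be the coherent sheaf of rational sections of $\Lie G$ on $X_n$ generated by $\Lie G$ and $\Ad(\sigma^{-1})\Lie(\Aut E)$. Changing $g$ and $h$ by elements congruent to $1$ modulo $J$ shows that $\cN\otimes J$ acts on the admissible lifts.

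This action is transitive. Indeed, let $g\,t\,h$ and $g'\,t\,h'$ be two admissible lifts. Modulo $J$, the element $k=g'^{-1}g$ satisfies $t^{-1}kt=h'h^{-1}$. By Lemma \ref{lift}, $k$ has a lift $k'$ for which $t^{-1}k't$ is integral. Replace $(g',h')$ by
$$\bigl(g'k',\ (t^{-1}k't)^{-1}h'\bigr).$$
This leaves $g'\,t\,h'$ unchanged, and makes $(g',h')$ congruent to $(g,h)$ modulo $J$.

So the admissible lifts form a torsor under $\cN\otimes J$, a direct sum of copies of $\cN$. Now $\cN$ is a quotient of a trivial vector bundle, since $\Lie G$ and $\Lie(\Aut E)$ are free $R$-modules. Furthermore, $H^1(X_n,\cO)=0$, and $H^2$ vanishes on all coherent sheaves because the fibers of $X_n\to X$ have dimension at most one. Hence $H^1(X_n,\cN)=0$, which proves the claim.

\step{E}{Conclusion}
We now have compatible admissible sections over all the $X^{(m)}$. Embed $\tilde E$ in an affine space over $S$. On a fixed \'etale cover of $\bX$ which splits $G$ and trivializes $\tilde E$, each coordinate function lies in a $G_0\times G_0$-submodule of finite rank. Its value at $g\,t\,h$ is therefore an integral linear combination of the values at $t$ of a fixed finite set of characters.

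Hence there is an $N$, independent of $m$, such that the coordinates of our sections lie in $\cO(N\mathbf D)$. By the existence theorem they come from sections of $\cO(N\mathbf D)$ over $\bX_n$, and these define a section of $\tilde E$ over $\bX_n\setminus\mathbf D$. Thus $\tilde E$ is rationally trivial.
\end{proof}

\movement{Variation 3: a semistable scheme}

Say that a regular local $O$-algebra $R$ is {\it semistable with $r$ branches} if
$$\pi=x_1\cdots x_r,$$
where the $x_i$ are part of a regular system of parameters, and if $R/\q$ is geometrically regular over $\kappa$, where $\q=(x_1,\dots,x_r)$. The last condition is automatic if $\kappa$ is perfect. For $r=1$ these are the rings geometrically regular over $O$, so the conjecture holds for them.

Semistability can be checked on completions. So if $A$ is semistable with $r$ branches, then so is $\tilde C(A,\delta)$.

Let $N_r=\Spec O[x_1,\dots,x_r]/(x_1\cdots x_r-\pi)$, and call the closed point where all $x_i$ vanish its {\it origin}. The map to $R$ from the local ring at the origin is flat, with geometrically regular closed fiber. By Andr\'e's theorem \cite{andre} it is a regular homomorphism, its source being excellent. By Popescu's theorem \cite[07GC]{stacks}, $R$ is then a filtered colimit of local rings of smooth $N_r$-schemes at points over the origin. These rings are again semistable with $r$ branches.

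\begin{thm}[Reduction to the deepest stratum]\label{stratum}
Let $r\ge2$, and suppose that the conjecture holds for all semistable local $O$-algebras with $r-1$ branches. Let $R$ be semistable with $r$ branches, and let $G$ be reductive over $R$. Then every $G$-bundle $E$ over $R$ which is trivial over $R_\q$ is trivial.
\end{thm}

\begin{proof}
The bundle is trivial over $R[1/\phi]$ for some $\phi\notin\q$. If $\phi$ is a unit there is nothing to prove, so assume it is not. The group, the bundle, $\phi$ and the trivialization all descend to some term of the colimit above. So we may assume that $R=\cO_{X,x}$, where $X$ is affine and smooth over $N_r$.

We will change $X$ several times, always preserving the following situation.

\begin{quote}
There is a smooth map $X\to W=N_r\times_OB'$, with $B'$ smooth and affine over $O$, taking $x$ to a point $w$ over the origin. The bundle $E$ is trivial where $\phi\ne0$, and $\phi$ is nonzero in the local ring at $x$ of the fiber $X_w$.
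\end{quote}

At the outset $B'=\Spec O$. We shrink $X$ around $x$ as needed. We may also replace $X$ by a smooth $X$-scheme with a section, and $x$ by its image under the section, since triviality of the pullback of $E$ then implies that of $E$.

\step{A}{Making the group constant}
By Lemma \ref{param}(b), $G$ is the pullback of $G_B$ by a map $f:X\to B$. The map
$$X\times GL_n\to X\times B,\qquad(z,g)\mapsto(z,gf(z)),$$
is smooth. Replace $X$ by $X\times GL_n$, with the section $g=1$, and take $B'=B_O$. The new fiber through $x$ is flat over the old one, so $\phi$ remains nonzero on it. Since $G_B$ is equivariant, the group $G$ is now pulled back from $B'$. It will remain so.

\step{B}{Making the fiber a curve with a rational point}
Choose a closed embedding $X\subset\A^k_O$. Replace $X\to W$ by $X\times\A^k\to W\times\A^k$, using the graph of the embedding as the section. Then $x$ and $w$ have the same residue field $K$.

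Lift a regular system of parameters of $\cO_{X_w,x}$ to functions $t_1,\dots,t_m$ on $X$. Here $m\ge1$, since $\phi$ is a nonzero nonunit on the fiber. A nonzero power series in $K[[t_1,\dots,t_m]]$ remains nonzero after a substitution $t_i=t_m^{n_i}$ for $i<m$, with suitable exponents $n_i$. Use the functions $t_i-t_m^{n_i}$ to replace $W$ by $W\times\A^{m-1}$. Now $X\to W$ is a smooth curve, $x$ is a rational point of its fiber, and $\phi$ has finite order there. Squaring $\phi$, we may assume that this order is at least two.

\step{C}{Descending the bundle to $W\times\A^1$}
Let $F=\cO_{W,w}$, and let $Z\subset X_F$ be the zero scheme of $\phi$. After shrinking, $Z$ is quasi-finite over $F$, and $x$ is the only point of its closed fiber. By Zariski's main theorem, $Z$ is open in a finite $F$-scheme $\bar Z$. Choose a function $t$ on $\bar Z$ whose restriction to the closed fiber generates the maximal ideal at $x$ and equals $1$ at the other points.

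Let $R_0$ be the localization of $F[t]$ at $(\m_F,t)$. The only point of $\bar Z$ over its closed point is $x$, so $R/\phi=\cO_{\bar Z,x}$ is finite over $R_0$. Its quotient by $(\m_F,t)$ is $K$. By Nakayama's lemma, $R_0\to R/\phi$ is surjective, with kernel $\mathfrak b$, say.

Lift $t$ to $R$. As $\phi$ has order at least two, the lift is a uniformizer of the fiber at $x$. Hence $R_0\to R$ is local and essentially \'etale. The local ring $R/\mathfrak bR$ is essentially \'etale over $R_0/\mathfrak b$ and retracts onto it, so the two are equal. Thus $\mathfrak bR=\phi R$. By faithful flatness $\mathfrak b$ is principal, and we may assume that $\phi$ lies in $R_0$ and generates $\mathfrak b$.

So $R_0\to R$ is flat and induces an isomorphism $R_0/\phi\cong R/\phi$. The group $G$ is defined over $R_0$. We may therefore glue $E$ to the trivial bundle over $R_0[1/\phi]$; see \cite{cto} or \cite{mb}. This gives a rationally trivial $G$-bundle $E_0$ over $R_0$ whose pullback to $R$ is $E$.

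\step{D}{Smoothing a node}
Put $u=x_{r-1}$, $v=x_r$ and $\delta=uv$. Then $N_r$ is the conic bundle $uv=\delta$ over $N_{r-1}$, the latter having coordinates $x_1,\dots,x_{r-2},\delta$. The ring $R_0$ is a local ring of $N_r\times B'\times\A^1$ at a point over the origin. Consequently
$$R_0=C(A,\delta),$$
where $A$ is a local ring of $N_{r-1}\times B'\times\A^1$ at a point over the origin. This $A$ is semistable with $r-1$ branches, and $G$ is defined over $A$ by Step A.

By Proposition \ref{smoothing}, $E_0$ is the restriction of a rationally trivial $G$-bundle over $\tilde C(A,\delta)$. That ring is also semistable with $r-1$ branches, so by hypothesis the bundle is trivial. Hence $E_0$ and $E$ are trivial.
\end{proof}

\begin{cor}\label{corner}
Suppose that, for $2\le s\le r$, the conjecture holds for the semistable local rings essentially of finite type over $O$ which have $s$ branches and dimension $s$. Then it holds for all semistable local $O$-algebras with at most $r$ branches, whatever their dimension.
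\end{cor}

\begin{proof}
Use induction on $r$, the case $r=1$ being Theorem \ref{liu}. Let $E$ be rationally trivial over a ring $R$ with $r$ branches. By the colimit description we may assume that $R$ is essentially of finite type. Then $R_\q$ has $r$ branches and dimension $r$, so $E$ is trivial over it. Now apply Theorem \ref{stratum}.
\end{proof}

\movement{Variation 4: a double crossing}

\begin{thm}[Triviality for double crossings]\label{double}
The conjecture holds for every semistable local $O$-algebra with at most two branches.
\end{thm}

\begin{proof}
Combine Theorem \ref{surface} with Corollary \ref{corner}.
\end{proof}

The Main Theorem is the case $O=\Z_{(p)}$. More generally, the conjecture now holds for every local ring of a strictly semistable $O$-scheme whose special fiber has no triple points.

\begin{cor}[Uniqueness for double crossings]
Let $R$ be as in Theorem \ref{double}, with fraction field $K$.

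{\rm (a)} For every reductive $R$-group $G$, the map $H^1(R,G)\to H^1(K,G)$ is injective.

{\rm (b)} Two reductive $R$-groups which are isomorphic over $K$ are isomorphic.
\end{cor}

\begin{proof}
For (a), apply the theorem to the $\Aut E$-bundle $\Isom(E,E')$. For (b), the components of $\Isom(G,G')/G^{\ad}$ are finite \'etale over $R$, so the given $K$-point extends to an $R$-point. The fiber over it is a rationally trivial $G^{\ad}$-bundle, and hence has a section.
\end{proof}

The first variation can now be repeated over a ramified base.

\begin{cor}
Let $G$ be reductive over a semistable local $O$-algebra $A$ with at most two branches, and let $\delta\ne0$ lie in its maximal ideal. Then every rationally trivial $G$-bundle over $C(A,\delta)$ is trivial.
\end{cor}

\begin{proof}
As for Theorem \ref{conic}, with Theorem \ref{double} in place of Theorem \ref{liu}.
\end{proof}

This covers, for instance, the local ring at the origin of the triple point $xyz=\pi$, for groups defined over $O$.

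By Corollary \ref{corner}, what remains for semistable schemes is a single case for each $r\ge3$, namely $r$ branches in dimension $r$. The proof of Theorem \ref{surface} does not extend to it as it stands. The exceptional fibers then have dimension greater than one, so the vanishing in Step D is lost.

\movement{Appendix: two lemmas on the big cell}

Let $G_0$ be a pinned split reductive group over $\Z$, with maximal torus $T$ and opposite Borel subgroups $B^\pm=TU^\pm$. Let $P=LU_P$ be a standard parabolic subgroup, and let $d$ be the dimension of $U_P$. The module $\bigwedge^d\Lie G_0$ has a basis of weight vectors, formed by wedging elements of a Chevalley basis. One of them, $v_P$, spans $\bigwedge^d\Lie U_P$; let $\chi_P$ be its weight.

Let $\Delta_P(g)$ be the coefficient of $v_P$ in $gv_P$. This function is invariant under conjugation by $T$. By the Bruhat decomposition, it is invertible exactly on the open cell $U_P^-LU_P$. For $P=B^+$ we drop the subscript. Then $\chi$ is the sum of the positive roots, $\Delta(1)=1$, and
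$$\Delta(b^-gb^+)=\chi(b^-)\Delta(g)\chi(b^+)\qquad\text{for } b^\pm\in B^\pm.$$

\begin{lem}\label{normal}
Let $\cO$ be a normal Noetherian domain with fraction field $K$. Suppose that $\sigma\in G_0(K)$ satisfies $\Delta(\sigma)\ne0$ and $\Delta(g\sigma h)\in\Delta(\sigma)\cO$ for all $g,h\in G_0(\cO)$. Then $\sigma\in G_0(\cO)\,t\,G_0(\cO)$ for some $t\in T(K)$ such that $\alpha(t)\in\cO$ for all positive roots $\alpha$.
\end{lem}

\begin{proof}
Write $\sigma=u^-tu^+$ over $K$. We show first that $u^+\in U^+(\cO)$. It suffices to check this over each localization $\cO'$ at a prime of height one.

The flag variety is proper, so $u^+=bk$ with $b\in B^-(K)$ and $k\in G_0(\cO')$. The translates of the big cell by the Weyl group cover $G_0$, so $\Delta(kn)$ is a unit of $\cO'$ for some Weyl representative $n\in G_0(\Z)$. Since
$$\Delta(\sigma n)/\Delta(\sigma)=\Delta(u^+n)=\chi(b)\Delta(kn),$$
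we have $\chi(b)\in\cO'$. Then $1=\Delta(u^+)=\chi(b)\Delta(k)$ shows that $\Delta(k)$ is a unit. Thus $k\in B^-(\cO')U^+(\cO')$, and by uniqueness of the factorization $u^+\in U^+(\cO')$. By symmetry, $u^-\in U^-(\cO)$.

Hence $t$ satisfies the same hypothesis as $\sigma$. If $n$ represents the reflection in a simple root $\alpha$, then $\Delta(n^{-1}tn)/\Delta(t)=\alpha(t)^{-2}$. By normality, $\alpha(t)^{-1}\in\cO$. Conjugating $t$ by the longest element of the Weyl group completes the proof.
\end{proof}

\begin{lem}\label{lift}
Let $\cO'\to\cO$ be a surjection of local rings, and let $f\in\cO'$ be a zero divisor in neither ring. Let $t\in T(\cO'[1/f])$ satisfy $\alpha(t)\in\cO'$ for all positive roots $\alpha$. If $k$ and $t^{-1}kt$ both lie in $G_0(\cO)$, then $k$ lifts to some $k'\in G_0(\cO')$ with $t^{-1}k't\in G_0(\cO')$.
\end{lem}

\begin{proof}
Let $P$ be the standard parabolic whose Levi factor $L$ has as its roots those $\alpha$ for which $\alpha(t)$ is a unit. For the roots of $U_P$, then, $\alpha(t)$ lies in the maximal ideal. So does $(\chi_P-\mu)(t)$, for the weight $\mu$ of any basis vector other than $v_P$. Therefore
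$$t^{-1}kt\,v_P\equiv\Delta_P(k)\,v_P$$
modulo the maximal ideal of $\cO$. The left-hand side is nonzero modulo that ideal, so $\Delta_P(k)=\Delta_P(t^{-1}kt)$ is a unit.

Thus $k$ and $t^{-1}kt$ both lie in the open cell. Write $k=u^-lu$. By uniqueness of the factorization over $\cO[1/f]$, the conjugate of each factor is defined over $\cO$.

Conjugation by $t^{-1}$ preserves $L(\cO')$ and takes $U_P^-(\cO')$ into itself. So we may lift $u^-$ and $l$ arbitrarily. Finally, write $u=\prod x_\alpha(c_\alpha)$ as an ordered product of root elements. Then $t^{-1}ut=\prod x_\alpha(c_\alpha/\alpha(t))$, so $c_\alpha=\alpha(t)e_\alpha$ with $e_\alpha\in\cO$. Lifting the $e_\alpha$ gives the required lift of $u$.
\end{proof}

\end{document}
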